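\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb, mathrsfs}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\para}[1]{\par\medskip\refstepcounter{equation}\noindent\textit{(\theequation) #1.}\ }
\newcommand{\on}{\operatorname}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\LD}{{}^L G}
\newcommand{\LM}{{}^L\! M}
\newcommand{\dif}{\mathscr{D}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cV}{\mathscr{V}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frt}{\mathfrak{t}}
\newcommand{\frC}{\mathfrak{C}}
\newcommand{\frM}{\mathfrak{M}}
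\newcommand{\frU}{\mathfrak{U}}
\newcommand{\frZ}{\mathfrak{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}
\title{\textbf{Quantum Geometric Langlands Correspondence with Tame and Wild Ramification}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $G$ be a complex simple group of adjoint type, $\LD$ its Langlands dual, and $D$ a non-zero effective divisor, with arbitrary multiplicities, on a smooth projective curve of genus at least $4$ (most cases of genus $2$ and $3$ are also allowed). We construct an equivalence between the derived categories of twisted $\dif$-modules on the stacks of $G$-bundles and of $\LD$-bundles, ramified along $D$ with very general local parameters. It holds at every irrational level, and at all but finitely many rational ones. The kernel is a quantization of the Poincar\'e sheaf of the dual Hitchin fibrations.
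\end{abstract}

\section{Introduction}

The geometric Langlands equivalence, now a theorem \cite{gr}, is expected to be the limiting member of a one-parameter family. For a non-zero level $\kappa$, measured from the critical one, $\kappa$-twisted $\dif$-modules on $\Bun_G$ should correspond to $\dif$-modules on $\Bun_{\LD}$ twisted by $-\kappa^{-1}$. This \emph{quantum} correspondence was proposed by V.~Drinfeld and A.~Stoyanovsky (see \cite{st, ga}). A.~Polishchuk and M.~Rothstein proved it for $\mathrm{GL}(1)$ \cite{pr}, and R.~Travkin obtained a generic version for $\mathrm{GL}(n)$ in characteristic $p$ \cite{tr}. A recent preprint \cite{oa} establishes it for all simple groups at irrational $\kappa$.

Those results are unramified. Gauge theory also predicts dualities with tame and wild ramification \cite{gw, wi}, about which much less is known, even at the critical level. Equivalences have been constructed in rank two on the projective line \cite{ar1, af}. For general groups, steps towards the tame case are taken in \cite{fae, nam}.

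E.~Frenkel and C.~Teleman \cite{ft} approached the correspondence through deformation theory. They computed the self-extensions of the critically twisted $\dif$ and showed that its deformations are unobstructed, obtaining an equivalence in the formal neighborhood of opers. They also observed that a change of level quantizes the moduli of local systems, and that their $\Ext$-algebra then collapses, because the Hitchin Hamiltonians are obstructed by the Chern class of the twist.

In this paper we apply the same plan to the kernel of the correspondence, and use the obstruction to pass from a partial equivalence to a complete one. The result, Theorem~\ref{main}, is an equivalence
\[
\bD_{\kappa,\lambda}(G,D)\;\simeq\;\bD_{-\kappa^{-1},\,\kappa^{-1}\lambda}(\LD,D)
\]
between the full derived categories of twisted $\dif$-modules with ramification along a divisor $D$. The local parameter $\lambda$ is a very general Cartan-valued polar part along $D$. For reduced $D$, these are the twisted $\dif$-modules on the stacks of parabolic bundles; multiple points give wild ramification. All Dynkin types are covered, as are all irrational levels and all but finitely many rational ones. We do not use the unramified theorems.

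The proof has three steps. We first extend the duality of smooth Hitchin fibers, due to R.~Donagi and T.~Pantev \cite{dp}, across codimension two in the Hitchin base (\S\ref{classical}). A computation of Hochschild cohomology then shows that the kernel has a unique quantization compatible with scaling (\S\ref{quantum}). This formal kernel comes from an algebraic bimodule, invertible up to an error which lives over a proper subvariety of the base (\S\ref{algebraic}). Finally, reduction modulo $p$ shows that at irrational level there is no room for such an error (\S\ref{charp}). We never need the classical duality over the worse fibers.

Deformations of Fourier--Mukai kernels were studied by D.~Arinkin \cite{ar2}, for rank two and smooth spectral curves, and in general by Y.~Toda \cite{to}. Our first step combines methods from \cite{bkr, bm, ar3}. The last uses T.~Bitoun's bound on the degree of $p$-supports \cite{bit} and the splitting argument of non-abelian Hodge theory in characteristic $p$ \cite{cz2}.

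\begin{remark}
We do not treat special values of $\lambda$, nor do we determine the finite set of excluded rational levels; we expect the equivalence to hold at all non-zero levels. Our kernel is specified by its classical limit. Its compatibility with the local Whittaker and Kac--Moody constructions of \cite{ga} is not addressed here.
\end{remark}

\section{Warm-up: the case $G=\LD=\mathrm{GL}(1)$}\label{warm}

The inversion of the level can be seen to first order. For an abelian variety $A$ with dual $A^\vee$,
\[
HH^1(A)=H^0(A;T)\oplus H^1(A;\cO)=\on{Lie}A\oplus\on{Lie}A^\vee .
\]
The Fourier--Mukai transform exchanges translations with line bundles. With a suitable sign for the Poincar\'e bundle, it acts on this space by $(u,v)\mapsto(v,-u)$.

A multiple $\kappa$ of a polarization gives a map $\on{Lie}A\to\on{Lie}A^\vee$ and a ring of twisted differential operators on $A$. The latter deforms $T^\vee A$, with first-order class $\alpha=\pi+\pi(c_1(\kappa))$ in $HH^2$; here $\pi$ is the Poisson bivector. If $f$ is a function on $T^\vee_0A$, with Hamiltonian vector field $u$, the obstruction to keeping $f$ central is the Gerstenhaber bracket
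\begin{equation}\label{bracket}
[\alpha,f]=(u,\kappa u).
\end{equation}
The second component is the contraction which produces the odd generators in \cite{ft}. The transform of \eqref{bracket} is $(v,-\kappa^{-1}v)$, with $v=\kappa u$. This is the same expression for $T^\vee A^\vee$ at level $-\kappa^{-1}$, in agreement with \cite{pr}. For a simple group, this computation will suffice to match the deformations to all orders.

\section{The constructions of Hitchin and of Donagi--Pantev}

Let $\Sigma$ be a smooth connected projective curve of genus $g$, $D$ an effective divisor of degree $d\ge1$, and $L=K_\Sigma(D)$. Fix $T\subset B\subset G$, with Weyl group $W$.

\smallskip
\emph{Throughout, $G$ is simple and adjoint, $g\ge2$ and $g+d\ge5$. For $G=\mathrm{PGL}(2)$ we also require $g\ge3$.}
\smallskip

When $d$ is odd, the bundle $\rho(L)$ underlying the Hitchin section may exist only for the adjoint form of $\LD$. In that case $\Bun_{\LD}$ denotes the stack of bundles twisted by the gerbe of its liftings.

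\para{Ramified $\dif$-modules}
A level is an invariant form $\kappa$ on $\frg$, also viewed as a map $\frt\to\frt^*$. We normalize so that $\kappa=0$ gives differential operators on half-densities, and $\Theta=\det\RG(\Sigma;\ad)^{-1}$ shifts $\kappa$ by the Killing form. The \emph{rational} levels are the rational multiples of that form.

Write $G_D=G(\cO_D)$, and similarly for other groups and Lie algebras. Bundles trivialized along $D$ form a $G_D$-torsor over $\Bun_G$. Let $\dif$ denote the $G_D$-invariant $\kappa$-twisted differential operators on this torsor. Thus, $\dif$-modules are the weakly equivariant twisted modules on the torsor, and on a small smooth chart $S$ of $\Bun_G$ they are modules over $\dif_S\otimes U\frg_D$.

The center $\frZ$ of $U\frg_D$ is a polynomial ring over which $U\frg_D$ is free (see the appendix to \cite{mu}). An element $\lambda\in\frt_D^*=\frt^*\otimes H^0(L|_D)$ gives a character of $\frZ$, through the action on $\lambda$-twisted half-densities on $G_D/B_D$. Let $\bD_{\kappa,\lambda}(G,D)$ be the derived category of quasi-coherent modules over the corresponding quotient of $\dif$. When $D$ is reduced and $\lambda$ is regular, Beilinson--Bernstein localization identifies it with the category of $(\kappa,\lambda)$-twisted $\dif$-modules on the stack of bundles with flags along $D$.

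\begin{theorem}\label{main}
Let $\kappa$ be irrational, or rational and outside a finite set depending on $G,\Sigma,D$. For $\lambda$ outside a countable union of hypersurfaces in $\frt_D^*$, there is an equivalence
\[
\bD_{\kappa,\lambda}(G,D)\simeq\bD_{-\kappa^{-1},\,\kappa^{-1}\lambda}(\LD,D).
\]
These equivalences are the specializations of one coherent bimodule $\cK$. It has a good filtration whose symbol, over the locus of smooth cameral curves, is the Poincar\'e bundle of the dual Hitchin fibrations.
\end{theorem}

Let $\bK$ be the fraction field of $\frZ$, and call a module \emph{torsion} if it vanishes after tensoring with $\bK$. We will construct the equivalence over $\bK$. All the data are defined over a countable subfield of $\bC$, and the theorem follows by extension of scalars along any $\lambda$ which is generic over that subfield.

\para{The Hitchin map}
The symbols of $\dif$ are the functions on the Poisson stack $\frM$ of bundles with a Higgs field in $H^0(\ad^*\otimes L)$. Consider the Hitchin map, followed by restriction to $D$:
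\[
\frM\xrightarrow{\ \chi\ }\bH=\bigoplus_{e\in\exp(\frg)}H^0(\Sigma;L^{e+1})\longrightarrow\Lambda=\bigoplus_{e\in\exp(\frg)}H^0(D;L^{e+1}).
\]
We have $\on{gr}\frZ=\bC[\Lambda]$. The second map is onto, with fibers of dimension
\[
N=(g-1)\dim G+d\dim G/B .
\]
Near an everywhere regular Higgs field with finite automorphism group, the symplectic leaves are the fibers of $\frM\to\Lambda$. Let $\Bun^0\subset\Bun_G$ be the open substack where $H^0(\ad)=0$. Its preimage $\frM^0$ is the total space of $\cV=\RG(\Sigma;\ad^*\otimes L)$, which is a vector bundle there.

\begin{lemma}\label{flat}
The stack $\frM$ is a local complete intersection, and $\chi$ is flat of relative dimension $N$. The complements of $\Bun^0$ and of $\frM^0$ have codimension at least $4$.
\end{lemma}

\begin{proof}
We follow \cite{gi}. A nilpotent Higgs field lies in the nilradical of some $B$-reduction. It therefore comes from a covector, on the $N$-dimensional stack of bundles with $B$-reduction along $D$, which pulls back to zero on $\Bun_B$. Such covectors form an isotropic set, so $\dim\chi^{-1}(0)\le N$. By scaling, all fibers obey this bound. Since $N+\dim\bH$ is the virtual dimension of $\frM$, the first statement follows.

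Bundles equipped with a section of $\ad$ which lies generically in a given orbit $O$ form a stack of dimension at most $\dim\Bun_G-(g-1)\dim O$ \cite[\S2.10]{bd}. Our assumptions give $(g-1)\dim O\ge4$ for $O\ne0$, which settles the case of $\Bun^0$. The fiber dimension of $\frM\to\Bun_G$ jumps by $h^0(\ad(-D))$. Sections of $\ad(-D)$ are nilpotent, so the same bound, for the finitely many nilpotent orbits, settles the case of $\frM^0$.
\end{proof}

The semistable locus $\frM^{ss}$ is smooth and of finite type. Its good moduli space $\mathsf M$ is projective over $\bH$, and a power of $\Theta$ descends to an ample bundle on it \cite{fal, hz}. We fix a quasi-compact open $\frU\subset\Bun_G$ containing the image of $\frM^{ss}$. All of this applies to $\LD$ as well. We identify the two Hitchin bases by means of $\kappa^{-1}:\frt^*\to\frt$.

\para{Mild degenerations}
We recall some results of Ng\^o \cite[\S\S3--4]{ngo}. For generically regular semisimple $a\in\bH$, a smooth Picard stack $P_a$ acts on $\frM_a$, with a dense open orbit which is a torsor. The affine part of $P_a$ has dimension $\delta(a)=\sum_z\delta_z$. Here $2\delta_z$ is the order of the discriminant of $a$ at $z\in\Sigma$, minus the rank of $1-w_z$, where $w_z\in W$ is the local monodromy. We call $z$ \emph{singular} if $\delta_z>0$, and a \emph{node} if $a$ has contact of order exactly two with the smooth part of the discriminant in $\frt^*/W$.

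\begin{lemma}\label{open}
There is a conic open subset $\bH^\circ\subset\bH$ with the following properties.
\begin{enumerate}
\item[(i)] Over $\bH^\circ$, for both groups, all Higgs bundles are stable with only central automorphisms, and the connected components of the Hitchin fibers are integral and match those of the stack of bundles.
\item[(ii)] For $a\in\bH^\circ$, either $\delta(a)\le1$, or the singular points are exactly two nodes.
\item[(iii)] The complement of $\bH^\circ$ has codimension at least $3$. None of its components of codimension $3$ is a union of fibers of $\bH\to\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h$ be the Coxeter number. Suppose that $a$ lies in the summand $H^0(L^h)$ and has a simple zero $z$. Then $w_z$ is a Coxeter element, so no parabolic reduction is preserved. The Higgs field is regular nilpotent at $z$, so its automorphisms are central. A Coxeter element lies in no proper reflection subgroup, so \cite[\S4.10]{ngo} gives $\pi_0P_a=\pi_1G$, and likewise for $\LD$. Thus (i) holds at $a$ and, by properness, near $a$. Sections of $L^h$ without simple zeros have codimension at least $\frac h2\deg L-g+1\ge4$. Hence (i) holds outside a closed cone of codimension at least $4$.

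Suppose next that $a(z)$ belongs to the stratum of $\frt^*/W$ with a Levi subgroup of semisimple rank $k$; this stratum has codimension $k$. If the top invariant of each simple factor vanishes only to first order, then $\delta_z=0$. So a singular point imposes at least $k+1$ conditions on the $1$-jet of $a$. For $k=1$, $\delta_z$ is the integer part of half the order of contact. For $k=2$ and a general $2$-jet satisfying the three conditions, the order of the discriminant and the rank of $1-w_z$ are $(3,1)$ in types $A_1^2$ and $A_2$, and $(4,2)$ in types $B_2$ and $G_2$. In each case $\delta_z=1$.

It follows that a singular point imposes two conditions on the $1$-jet, a singular point other than a node imposes three on the $2$-jet, and $\delta_z\ge2$ imposes four on the $3$-jet. As $\deg L^2\ge2g+5$, jets of total length at most $6$ can be prescribed freely. Letting the points move, we find that (ii) fails in codimension at least $3$, and at least $4$ if one of the points lies on $D$. Remove the closure of this locus. The general point of a component of codimension $3$ is then singular somewhere outside $D$. By Bertini's theorem, the general point of a fiber of $\bH\to\Lambda$ is not.
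\end{proof}

We write $M$ and $\LM$ for the two Higgs stacks over $\bH^\circ$. The first is a smooth variety, the second a $Z(\LD)$-gerbe over one, and both have trivial canonical bundle.

\para{Duality of the smooth fibers}\label{generic}
Over the locus where $a$ is transverse to the discriminant, the Hitchin sections identify $M$ and $\LM$ with dual Picard stacks \cite{dp, cz}. If $\tilde\Sigma$ is the cameral curve, their Lie algebras are
\[
H^1(\tilde\Sigma;\frt\otimes\cO)^W\quad\text{and}\quad H^1(\tilde\Sigma;\frt^*\otimes\cO)^W .
\]
The duality is given by pull-back along the Abel--Jacobi maps, that is, along Hecke modifications. A modification by a coweight $\beta$ changes a line bundle of level $\kappa$ by the line of weight $\kappa(\beta)$ at that point. So the polarization $c_1(\kappa)$ acts on the Lie algebras through $\kappa:\frt\to\frt^*$.

The Hamiltonian vector field $u$ of $f\in\bC[\bH]$ is the image of $df\in H^1(\tilde\Sigma;\frt\otimes\cO(-D))^W$. With our identification of the bases, its Hamiltonian vector field on $\LM$ is $\kappa u$. The computation of \S\ref{warm} therefore applies to the smooth fibers.

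\para{Technical aside on microlocalization}\label{micro}
For a vector bundle $E$ on $\frU$, let $\dif_E$ be the induced module. Every coherent module with a good filtration has a strict left resolution by such modules.

The Rees module $B_\hbar$ of a filtered module $B$, reduced modulo $\hbar^n$, localizes over $\frM|_\frU$. For a conic open $O$, we define a filtered complex by
\[
F_j\RG(O;B)=\mathbf R\varprojlim_n\RG(O;B_\hbar/\hbar^n)_j .
\]
Its associated graded is $\RG(O;\on{gr}B)$. The same construction can be made locally on $\frU$, or along one factor of a product.

Over $M$, quantum Hamiltonian reduction from a chart gives a $\bG_m$-equivariant sheaf of algebras $\cA$ deforming $\cO_M$, and $B$ localizes to an $\cA$-module. The parameter $\hbar$ and the linear functions of the Higgs field have weight one. The first-order class of $\cA$ is $\alpha=\pi+\pi(c_1(\kappa))$: the second term is absent at $\kappa=0$, because operators on half-densities have a transpose. We define ${}^L\!\cA$ in the same way, at level $-\kappa^{-1}$.

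\section{Classical duality in codimension two}\label{classical}

\begin{proposition}\label{fm}
The Poincar\'e bundle extends to a $\bG_m$-equivariant maximal Cohen--Macaulay sheaf $\cP$ on $M\times_{\bH^\circ}\LM$, which is the kernel of an equivalence of derived categories.
\end{proposition}

\begin{proof}
Work with one component of $M$, of dimension $m=N+\dim\bH$. Let $Y$ be the closure of the relative $\on{Pic}^0$ of the smooth fibers, inside the relative moduli space of rank one torsion-free sheaves. It is projective over $\bH^\circ$, of dimension $m$. Write $F_y$ for the sheaf on $M$ given by $y\in Y$, and put
\[
\Gamma=\{(y,y')\mid\Ext^\bullet_M(F_y,F_{y'})\ne0\}.
\]
We use the criterion of \cite[\S6]{bm}, in the quasi-projective form of \cite[\S6]{bkr}: if $\dim\Gamma\le m+1$, then $Y$ is smooth with relatively trivial canonical class, and the (twisted) universal sheaf gives an equivalence.

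\emph{Step 1: it suffices to show that $\dim Y_a\le N$.} This is Arinkin's argument \cite{ar3}. Write $P_a$ for the neutral component. Each $F_y$ with $y\in Y_a$ is $P_a$-invariant, as invariance is a closed condition on stable sheaves. Its pull-back by the action is thus $e_y\boxtimes F_y$, for a line bundle $e_y$ on $P_a$. If $(y,y')\in\Gamma$, then some $\Ext^i_{M_a}(F_y,F_{y'})$ is non-zero. Its tensor product with $e_{y'}e_y^{-1}$ is a trivial bundle, so $e_{y'}e_y^{-1}$ has finite order.

Now let $q\in P_a$ act on $Y_a$ by tensoring with $q^*\Theta\otimes\Theta^{-1}$. This multiplies $e_{y'}$ by the restriction of that bundle to the open orbit. Being ample, $\Theta$ restricts there to the pull-back of an ample bundle on the abelian quotient of $P_a$. So the change in $e_{y'}$ has finite order only for $q$ in countably many cosets of the affine part. The fibers of $\Gamma\to Y$ therefore have dimension at most $\dim Y_a-N+\delta(a)$. Since $\delta\ge i$ occurs in codimension $i$ in $\bH^\circ$, the bound $\dim Y_a\le N$ gives $\dim\Gamma\le m$.

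\emph{Step 2: the bound when $\delta\le1$.} For $\delta=0$ the fiber is an abelian variety. For $\delta=1$ its normalization $\tilde M_a$ is a $\mathbb P^1$-bundle over the abelian quotient of $P_a$. The dualizing sheaf of $M_a$ is generated by the invariant volume form, so the conductor is the polar divisor of that form: two sections, or twice one section.

The corank of $d\chi$ is bounded by the dimension of the stabilizer in $P_a$, which is the colength of the regular centralizer in the centralizer of the Higgs field. It is therefore at most one. Transversally to a singular orbit, $M_a$ is then a plane curve whose conductor has multiplicity at most two on each branch: a node, a cusp, a tacnode or an ordinary triple point. Each of these has finitely many rank one torsion-free modules.

An invariant sheaf $F$ is locally pulled back from one of these modules; in particular, it is Cohen--Macaulay. The sheaves of a given local type form a torsor under the Picard group of the partial normalization $M'=\on{Spec}\mathscr End\,F$. The structure sheaf of the conductor, pushed down to $M_a$, is an extension of homogeneous line bundles on the singular orbits, at most two of which are trivial. The constants account for one. Hence $h^0(\cO_{\tilde M_a}/\cO_{M'})\le1$, and $h^1(\cO_{M'})\le N$, as required.

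\emph{Step 3: identification of $Y$.} Over the locus $\delta\le1$, we now know that $Y$ and the coarse space of $\LM$ are birational, smooth, relatively projective and relatively minimal. They are thus isomorphic in codimension one. By Lemma~\ref{flat}, $\on{Pic}\LM=\on{Pic}\Bun_{\LD}$, which has rank one. So their relatively ample classes correspond, and they are isomorphic.

On the gerbe $\LM$, the twist of the universal sheaf is generically trivial by (\ref{generic}), hence trivial. We obtain $\cP$ over this locus. It matches the components of $M$ with the characters of $Z(\LD)$.

\emph{Step 4: two nodes.} At a node, the local deformation problem of a non-regular Higgs field is that of the $\mathfrak{sl}(2)$-valued field $\left(\begin{smallmatrix}t&x\\ y&-t\end{smallmatrix}\right)$, with invariant $t^2+xy$. Local deformations globalize, since $\Sigma$ is a curve. Near a fiber with two nodes, each Hitchin map is therefore a product of a smooth map and of at most two maps $(x,y)\mapsto xy$, with the same discriminants on both sides.

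The fiber product is thus locally a product of a smooth variety and at most two cones $xy=uv$. A reflexive rank one sheaf on it is an external product. For the reflexive extension of $\cP$, each factor is Cohen--Macaulay, as we see at nearby points with a single node. So the extension is Cohen--Macaulay, and hence flat over $\LM$ with torsion-free fibers. It defines a surjection $\LM\to Y$, giving $\dim Y_a\le N$. Steps 1 and 3 now apply over all of $\bH^\circ$.

Finally, the construction is compatible with scaling. On each component $\cP$ has only scalar automorphisms, so it admits an equivariant structure.
\end{proof}

\section{Hochschild cohomology and absence of obstructions}\label{quantum}

By Proposition~\ref{fm}, the self-extensions of $\cP$ on $M\times\LM$ are
\[
\Ext^\bullet(\cP,\cP)\cong HH^\bullet(M)\cong HH^\bullet(\LM)/\!\sim,
\]
where the last term stands for the product of the Hochschild cohomologies of the summands of $\bD(\LM)$ indexed by the characters of $Z(\LD)$. The second isomorphism preserves the Gerstenhaber bracket \cite{ke}. Recall that $HH^n(M)=\bigoplus_{i+j=n}H^i(M;\bigwedge^jT)$. Only the negative weights will matter.

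\begin{proposition}\label{hh}
\begin{enumerate}
\item[(i)] $HH^1(M)$ has no negative weights.
\item[(ii)] Let $o\in HH^2(M)$ have weight $-n<0$. If $n=1$, assume that $[o,f]$ vanishes over the generic point of $\bH$ for all $f\in\bC[\bH]$. Then $o\in H^2(M;\cO)$.
\item[(iii)] If, in addition, $[\pi,o]=0$ in $H^2(M;T)$, then $o=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemmas~\ref{flat} and~\ref{open}, $M$ and $\frM^0$ agree outside codimension $3$. We may thus compute $H^0$ and $H^1$ of vector bundles on $\frM^0$. There, $\cO$ has no negative weights, and the only negative weight in $H^i(T)$ is $-1$, with weight space $H^i(\Bun^0;\cV)$. The lowest weight in $H^0(\bigwedge^2T)$ is $-2$, with weight space $H^0(\Bun^0;\bigwedge^2\cV)$.

The Borel--Weil--Bott theorem at level zero \cite{te} gives
\[
\RG(\Bun;\ad_x)=T_x\Sigma[-1],\qquad H^0(\Bun;\ad_x\otimes\ad_y)=0\quad(x\ne y),
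\]
the first group being generated by the Atiyah class. This holds on each component of $\Bun_G$, since the components are related by Hecke correspondences with flag varieties as fibers. Integrating over $\Sigma$, we find on each component
\[
H^0(\cV)=H^0({\textstyle\bigwedge}^2\cV)=0,\qquad H^1(\cV)=H^0(\Sigma;\cO(D)).
\]
This proves (i), and (ii) for $n\ge2$.

Let $n=1$. The bivector part of $o$ kills every $df$, so it is a section of $\bigwedge^2\on{Lie}P$ over $\bH^\circ$. But $\on{Lie}P=\bigoplus_eH^1(\Sigma;L^{-e})\otimes\cO_\bH$ is generated in the positive weights $e$, so this part vanishes. The part in $H^1(T)$ is given by a section of $\cO(D)$. If that section is non-zero, with divisor $D'$, the class is a multiple of $\pi'(c_1(\Theta))$, where $\pi'$ is the Poisson structure coming from $L\cong K_\Sigma(D')$. Its bracket with a general $f$ is then non-zero, by ampleness of $\Theta$. This proves (ii).

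For (iii), let $Z$ be the complement of $M$ in the Cohen--Macaulay stack $\frM|_\frU$. The cohomology of $\cO$ on that stack has no negative weights. So $o$ is determined by its images in the local cohomology $\mathscr H^3_Z(\cO)$ at the generic points of the components of $Z$ of codimension $3$. These are regular, stable Higgs bundles. By Lemma~\ref{open}(iii), some Hamiltonian vector field is transverse to $Z$ there, and it acts injectively on the local cohomology. On the other hand, $[\pi,o]=0$ implies that it kills the image of $o$.
\end{proof}

\begin{theorem}\label{formal}
The sheaf $\cP$ has a flat, $\bG_m$-equivariant deformation $\widehat\cK$ to an $({}^L\!\cA,\cA)$-bimodule, unique up to isomorphism. The inverse kernel deforms in the same way, and the two deformations are inverse to each other.
\end{theorem}

\begin{proof}
The obstruction $o_n$ at order $\hbar^n$ lies in $HH^2(M)$, and the choices form a torsor under $HH^1(M)$, both in weight $-n$. Uniqueness follows from Proposition~\ref{hh}(i).

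The first obstruction is the difference $\alpha-{}^L\alpha$ of the first-order classes. By \S\ref{warm} and (\ref{generic}), its brackets with all $f$ vanish generically, so $o_1\in H^2(\cO)$. Both classes extend to second order, so $[\alpha,\alpha]=[{}^L\alpha,{}^L\alpha]=0$. Subtracting gives $[\alpha+{}^L\alpha,o_1]=0$, whose component in $H^2(T)$ is $2[\pi,o_1]$. Hence $o_1=0$.

For $n\ge2$, we have $o_n\in H^2(\cO)$ automatically. The passage from $\hbar^n$ to $\hbar^{n+2}$ is a square-zero extension. Its obstruction lies in $HH^2(\cA/\hbar^2)$ and reduces to $o_n$. So the Bockstein $[\alpha,o_n]$ vanishes, and again $o_n=0$.

The inverse kernel is a shift of the Cohen--Macaulay dual of $\cP$, and the same proof applies to it. The two compositions deform the diagonals, so they are the identity bimodules by uniqueness.
\end{proof}

It remains to match the local parameters.

\begin{proposition}\label{center}
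The two centers have the same image in $\on{End}\widehat\cK$. The resulting isomorphism between them carries the character $\lambda$ to $\kappa^{-1}\lambda$.
\end{proposition}

\begin{proof}
Work on one component. By invertibility, the homogeneous endomorphisms of $\widehat\cK$ are the central sections of $\cA$. The symbol of such a section is a Casimir function, so it lies in $\bC[\Lambda]$. The central sections thus form the Rees algebra of $\frZ$. The same holds for ${}^L\!\cA$, and we obtain a graded isomorphism $\iota$ which is as claimed modulo $\hbar$.

Suppose first that $D$ is reduced, so that both Rees algebras are $\bC[(\frt^*/W)^d][\hbar]$. Let $c$ be a $\bC[[\hbar]]$-point reducing to a general point of the discriminant, and let $\cA_c$ be the specialization of $\cA$. We claim that $HH^i(\cA_c)[\hbar^{-1}]$ vanishes for all large $i$ precisely when $c$ is not contained in the discriminant.

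If it is not, $c$ is a regular central character over $\bC(\!(\hbar)\!)$. By Beilinson--Bernstein localization, the quotient of $U\frg_D$ has finite projective dimension as a bimodule. The high Hochschild sheaves of $\cA_c$ are then killed by a power of $\hbar$.

If it is, choose a point of $M$ over $c(0)$ with semisimple residues; one exists in a fiber with a node on $D$. The completion of $\cA_c$ there is the product of a Weyl algebra and the quotient of $U_\hbar\mathfrak{sl}(2)$ by the singular central character \cite{lo}. Take the product of the standard module and the Verma module, and invert $\hbar$. Over $U\mathfrak{sl}(2)$, the self-extensions of this Verma module are those of the origin in the line of highest weights $s$, on which the Casimir is $s^2$. Over the quotient, they are therefore those of $\bC$ over $\bC[s]/s^2$. The class in $HH^2(\cA_c)$ which moves $c$ off the discriminant acts as the periodicity operator, so it is not nilpotent. The claim follows.

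As $\widehat\cK$ is flat over the center, it identifies the Hochschild cohomologies of corresponding specializations. Hence $\iota$ preserves the discriminant. Its leading deviation from the claimed map is then a vector field of negative weight tangent to the discriminant. Such a field lifts to a constant, $W^d$-invariant field on $(\frt^*)^d$, and must vanish.

For general $D$, choose a family of divisors over a smooth affine curve, passing through $D$ and generically reduced. All our codimension estimates hold on each fiber, so the constructions of $\cP$, $\widehat\cK$ and $\iota$ go through relative to this curve. The centers and their characters $\lambda$ vary in flat families, and the claim follows by continuity.
\end{proof}

\section{From the formal kernel to the equivalence}\label{algebraic}

Consider a coherent $\dif$-bimodule on $\frU\times\frU$ on which the two actions of $\frZ$ agree. Let $\on{SS}^{ss}$ denote the intersection of its characteristic variety with $\frM^{ss}\times\frM^{ss}$. We call the bimodule \emph{small} if $\on{SS}^{ss}$ is contained in the fiber product over $\bH$, and lies over a proper closed subset of $\bH$. The next lemma, which holds for both groups, is proved in \S\ref{charp}.

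\begin{lemma}\label{vanish}
\begin{enumerate}
\item[(i)] A coherent module whose characteristic variety has no semistable point is torsion.
\item[(ii)] If $\kappa$ is irrational, every small bimodule is torsion.
\item[(iii)] For any $\kappa$, a small bimodule with $\on{SS}^{ss}\subset\frM^{ss}\times_{\mathsf M}\frM^{ss}$ is torsion.
\end{enumerate}
\end{lemma}

Part (i) applies to any choice of $\frU$. Over $\bK$, restriction from $\Bun_G$ to $\frU$ is therefore an equivalence of categories, and we work on $\frU$ from now on.

\begin{proposition}\label{sections}
For a module $B$ with a good filtration and a vector bundle $E$, the map
\[
\RG(\frU;E^*\otimes B)\to\RG(\frM^{ss};E^*\otimes B)
\]
is an isomorphism over $\bK$. The same holds for sections of a bimodule along one factor.
\end{proposition}

\begin{proof}
Both functors have finite cohomological dimension, so we may take $B=\dif_{E'}$, or an external product of such modules. Call $E$ \emph{negative} for $E'$ if $H^{>0}(\frM^{ss};E^*\otimes E')=0$. The unstable locus has codimension at least $3$ and does not affect $H^0$ or $H^1$. For such a pair, therefore,
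\[
\on{gr}\Hom(\dif_E,\dif_{E'})=H^0(\frM^{ss};E^*\otimes E').
\]

Any graded coherent sheaf on $\frM^{ss}$ is a quotient of a sum of bundles $E''\otimes\Theta^{-k}$, with $k$ as large as we wish. By the displayed formula and Serre vanishing, we can lift generators of syzygies one step at a time. We obtain a filtered complex $Q_\bullet\to\dif_E$, whose terms $Q_j$ are induced from bundles negative for $E'$, and whose symbol is exact on $\frM^{ss}$. By Lemma~\ref{vanish}(i), it is a resolution over $\bK$. Comparing symbols shows that $\Hom(Q_\bullet,B)$ computes $\RG(\frM^{ss};E^*\otimes B)$.

It remains to check that $\Ext^i(\dif_E,B)\otimes\bK=0$ when $E$ is negative and $i>0$. We use induction on $i$. A given class in $H^i(\frU;E^*\otimes B)$ is killed by some surjection of vector bundles onto $E$, and we may arrange that $Q_0\to\dif_E$ factors through it. By induction, the class then comes from $H^i\Hom(Q_\bullet,B)$, which vanishes.
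\end{proof}

\para{Algebraization}
Define $\cK$ by taking the sections of $\widehat\cK$ over $M\times\LM$, as in (\ref{micro}), locally on $\frU\times{}^L\frU$. Let $j$ be the inclusion of $M\times\LM$ in the product of the Higgs stacks. The sheaf $\cP$ is Cohen--Macaulay, and the boundary of its support has codimension at least $3$. So $j_*\cP$ and $R^1j_*\cP$ are coherent \cite[Exp.~VIII]{sga}.

The successive obstructions to lifting a section of $j_*\cP$ are $\cO$-linear maps to quotients of $R^1j_*\cP$. Their images form an ascending chain, so only finitely many are non-zero, and all vanish over $\bH^\circ$. Thus $\cK$ is coherent, with a good filtration for which $\on{gr}\cK\subset j_*\cP$, and equality holds over $\bH^\circ$. The centers act as in Proposition~\ref{center}. We define $\cK'$ from the inverse kernel in the same way.

\para{The diagonal}
Let $\Delta$ be the identity bimodule. Its natural filtration has as symbol the direct image of $\cO_\frM$ under the diagonal map. Because of infinite stabilizers, this symbol is not coherent, and we need the following observation.

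\begin{lemma}\label{diagonal}
Every coherent sub-bimodule of $\Delta$ has $\on{SS}^{ss}\subset\frM^{ss}\times_{\mathsf M}\frM^{ss}$. All sufficiently large ones have the same microlocalization as $\Delta$ over $M\times M$.
\end{lemma}

\begin{proof}
The bimodule $\Delta$ is the union of the images of the maps $\dif_E\boxtimes\dif_E^*\to\Delta$ given by the identity of $\dif_E$. Microlocal endomorphisms of $\dif_E$ form a sheaf of algebras $\mathscr R$ on $\mathsf M$. Direct image to $\mathsf M$ is exact, so every local function on $\mathsf M$ is the symbol of a section of $\mathscr R$. The microlocal quotient $\dif_E\otimes_{\mathscr R}\dif_E^*$ is therefore coherent and supported on the fiber product over $\mathsf M$. Over $M\times M$ it equals $\Delta$, once $E$ contains all central characters.

Its module of relations is generated by global sections, after twisting by suitable vector bundles, as in the previous proof. By the codimension bound, these are algebraic sections of $\dif_E\boxtimes\dif_E^*$. They vanish in $\Delta$, since $\Delta$ embeds in its sections over $M\times M$.
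\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Form the convolution $\cC=\cK'\star\cK$ from a strict resolution of $\cK$ by induced bimodules, taking sections over the semistable locus of the middle factor. By Proposition~\ref{sections}, $\cC\otimes\bK$ is the kernel of the composite functor.

The symbol of $\cC$ is the classical convolution of $\on{gr}\cK'$ and $\on{gr}\cK$ over that locus. Its cohomology is coherent, because the moduli space is proper over $\bH$. It is supported on $\frM\times_\bH\frM$, and is the diagonal over $\bH^\circ$. Hence the $H^i\cC$ are coherent, and small for $i\ne0$.

Over $M\times M$, $H^0\cC$ is a flat equivariant deformation of the diagonal, so it agrees with $\Delta$ by Proposition~\ref{hh}(i). As $\frM$ is Cohen--Macaulay, $\Delta$ coincides with its own sections over $M\times M$. We thus obtain an algebraic map
\[
\varphi:H^0\cC\to\Delta
\]
with small kernel. By Lemma~\ref{diagonal}, its cokernel is a union of bimodules to which Lemma~\ref{vanish}(iii) applies, so it is torsion. For irrational $\kappa$, Lemma~\ref{vanish}(ii) disposes of $\ker\varphi$ and of the other $H^i\cC$. So $\cC\cong\Delta$ over $\bK$. The other composition is treated in the same way.

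For the rational levels, take $\kappa$ to be an indeterminate. The kernels and their filtrations spread out over a Zariski open set of values of $\kappa$. Since the semistable locus is smooth, only finitely many $H^i(\on{gr}\cC)$ meet $\frM^{ss}\times\frM^{ss}$; in the other degrees, Lemma~\ref{vanish}(iii) applies at every value of $\kappa$. The finitely many remaining $H^i\cC$ with $i\ne0$, together with $\ker\varphi$, are coherent and are killed by a single non-zero element of $\frZ[\kappa]$.

Outside a finite set of levels, they therefore specialize to torsion modules, and the image of $\varphi$ specializes to a bimodule with $\on{SS}^{ss}$ in the fiber product over $\mathsf M$. At such a level, Lemma~\ref{vanish}(iii) shows that the kernel of the specialized $\varphi$ is torsion, and its cokernel is torsion as before.
\end{proof}

\section{Vanishing of small bimodules}\label{charp}

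We now prove Lemma~\ref{vanish}. Here $G$ may be either of our two groups, and we regard $\kappa$ as a number by dividing by the Killing form.

\para{Supports modulo $p$}
Spread out all the data, including a good filtration, over a finitely generated ring, and reduce to $\overline{\mathbb F}_p$ for large $p$. By generic freeness, a module which is not torsion has non-zero specialization at a general $\lambda$ over this field. If $\kappa$ is irrational, we can arrange $\kappa'=\kappa^p-\kappa\ne0$ for arbitrarily large $p$. We omit Frobenius twists from the notation.

On a chart, a coherent module is finite over the $p$-center \cite{bmr}. Equivariance puts its support in the zero fiber of the moment map. Connections on $\Theta$ correspond to connections on the bundle itself \cite{fal}, so the Rees module has a $\bG_m$-stable closed support in the stack
\[
\frC\to\mathbb A^1
\]
of $t\kappa'$-connections with poles bounded by $D$. The fiber of this support at $t=0$ is the characteristic variety.

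The characteristic polynomial of the $p$-curvature defines an equivariant map $h:\frC^{ss}\to\bH\times\mathbb A^1$, which agrees with $\chi$ at $t=0$, up to Frobenius. It is proper on the moduli space \cite{hz}. If $\kappa'=0$, we take $h$ to be the Hitchin map.

A module with central character $\lambda$ is supported, at $t=1$, on the $2N$-dimensional locus $\frC_\lambda$ where the polar part has the same invariants as $\lambda'$, defined by $\lambda'(\xi)=\lambda(\xi)^p-\lambda(\xi^{[p]})$. Indeed, these relations hold among twisted differential operators on $G_D/B_D$. The quotient of $U\frg_D$ by $\lambda$ embeds in those operators, as one checks on symbols, using the integrality of the jets of the nilpotent cone \cite{mu}.

For general $\lambda$, the $p$-curvature (or the Higgs field, if $\kappa'=0$) of any point of $\frC_\lambda$ is regular semisimple along $D$. Moreover, the monodromy of its cameral cover fixes no non-zero weight, since such a weight would give a section of $K_\Sigma(D)$ whose residues do not add up to zero. In particular, all points of $\frC_\lambda$ are stable.

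\begin{proof}[Proof of Lemma~\ref{vanish}(i)]
If the module is not torsion, its support contains a point of some general $\frC_\lambda$. By properness of $h$, the $\bG_m$-orbit of this point has a semistable limit at $t=0$. That limit lies in the characteristic variety.
\end{proof}

Irrationality of the level enters only through the next lemma.

\begin{lemma}\label{divisible}
Let $\kappa'\ne0$ and let $\lambda$ be general. On an integral closed substack $F$ of a fiber of $h$ in $\frC_\lambda$, the bundle $\Theta$ is numerically a $p$-th power.
\end{lemma}

\begin{proof}
Let $E$ be the adjoint bundle on $\Sigma\times F$. Its spectral curve $C$ for the $p$-curvature is constant along $F$. Away from $D$, the Frobenius direct image $\mathrm{Fr}_*E$ is a module over the restriction to $C$ of the Azumaya algebra $\dif_\Sigma$. This algebra splits, because $C$ is a curve over an algebraically closed field. It is a matrix algebra over some open $\Sigma'\subset\Sigma\setminus D$ containing all the points where the $p$-curvature is not regular semisimple. Thus $\mathrm{Fr}_*E=\mathscr G^{\oplus p}$ on $\Sigma'\times F$.

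On the formal disk at each remaining point $z$, $E$ is the sum of a trivial Cartan bundle and of the root lines. Each root line has constant polar part and constant $p$-curvature. It is therefore the product of a connection independent of $F$ and a Frobenius pull-back, and the matrix units act on the first factor. Choosing lattices in those factors extends $\mathscr G$ across $z$. The bundles $\Theta$ and $\det\RG(\mathscr G)^{-p}$ then differ by powers of the fibers of the root lines at the points $z$.

These fibers are numerically trivial on $F$. Their classes are locally constant along the unramified part of the cameral cover, so they define a monodromy-invariant homomorphism from the root lattice, which must vanish.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{vanish}(ii) and (iii)]
Let $\cE$ be small and not torsion. Apply $h$ in both factors to the semistable part of the support of its Rees module. The image is a closed cone in $\bH\times\bH\times\mathbb A^1$, whose fiber at $t=0$ is a proper subset of the diagonal. By the graded Nakayama lemma, it is finite over the first copy of $\bH\times\mathbb A^1$, and it has smaller dimension.

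Now fix a general $\lambda$. Let $V$ be a component of maximal dimension of the support of $\cE_\lambda$. Write $w$ for the dimension of its image in the first factor, and let $F$ be a component of a general fiber, of dimension $f$. We have just shown that
\begin{equation}\label{small}
w<2N,\qquad\text{and $F$ lies in a fiber of $h$.}
\end{equation}

We compare two estimates for the degree of $F$. All constants $c_i$ below are positive and independent of $p$.

Cover $\frU$ by finitely many affine charts of relative dimension $s$, on which the twist and the $G_D$-torsor are trivial. Let $\tilde V$ be the preimage of $V$ in a product of two charts; it has dimension $w+f+2s$. As in \cite{bit}, embed the charts in affine space and use the Bernstein filtration, together with the standard filtration of $U\frg_D$. The Hilbert polynomial of $\cE_\lambda$ is independent of $p$, and the $p$-center is generated in degree $p$. If $\ell$ is the generic length of $\cE_\lambda$ along $\tilde V$, it follows that
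\[
\ell\cdot\deg\tilde V\le c_1\,p^{\,w+f+2s}.
\]
Differential operators on a chart $S$ form an Azumaya algebra of degree $p^{\dim S}$. A $\frg_D$-module whose $p$-character has regular semisimple leading term has dimension divisible by $p^{\,d\dim G/B}$ \cite{ct}. Counting both factors, we get $\ell\ge p^{2N+2s}$. Hence
\begin{equation}\label{degree}
\deg\tilde V\le c_1\,p^{\,w+f-2N}.
\end{equation}

In case (iii), the support of the Rees module, viewed on the moduli spaces, is proper over the first factor, with finite fibers at $t=0$. Every point flows to $t=0$, so all fibers are finite and $f=0$. Then \eqref{small} contradicts \eqref{degree} for large $p$.

In case (ii), embed the moduli space of $t$-connections in projective space by finitely many sections of a power of $\Theta$, chosen in characteristic zero. On our charts these are polynomials of bounded degree. Cutting $\tilde V$ by a point of the first chart and by $f$ general hyperplanes, B\'ezout's inequality gives
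\[
\Theta^f\cdot F\le c_2\deg\tilde V .
\]
On the other hand, $F$ is complete and its stabilizers have bounded order, so Lemma~\ref{divisible} gives $\Theta^f\cdot F\ge c_3\,p^f$. With \eqref{degree}, this yields $p^{2N-w}\le c_1c_2/c_3$, which contradicts \eqref{small} for large $p$.
\end{proof}

\end{document}
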